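# Two rigidity properties of the symplectic sum

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a loop theorem for the symplectic sum in dimension four. If a nonpositively curved Kähler surface, or a surface bundle with symplectic fibres, is written as a nontrivial sum, then the fundamental group of the neck injects. It follows that compact ball quotients, as well as certain non-Kähler symplectic 4-manifolds, are not nontrivial sums. We also exhibit two sums of the same pieces which are diffeomorphic and have homotopic almost complex structures, but are not weakly deformation equivalent.

## 1. Introduction

The symplectic sum of Gompf [Go] and McCarthy–Wolfson [MW] is the main source of closed symplectic 4-manifolds. Two basic questions about it are which manifolds it can produce, and when two of its products are the same.

For the second question we use the notion of McDuff and Symington [MS]. Call $(X,\omega)$ and $(X',\omega')$ **weakly deformation equivalent** if $\omega$ can be joined through symplectic forms to $\phi^*\omega'$ for some diffeomorphism $\phi:X\to X'$. They proved that several diffeomorphic sums are equivalent in this sense, and asked whether inequivalent forms exist on a 4-manifold, as Ruan [R] had shown they do in dimension six.

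Examples were found by McMullen–Taubes [MT], LeBrun [LeB], Smith [S] and Vidussi [V]. In all of them the reason is that no diffeomorphism matches the first Chern classes. The recently discovered non-isotopic forms on the 4-torus [T4] are pull-backs of one another, and so are equivalent. The long-standing candidates coming from Horikawa surfaces have also turned out to be equivalent [AAK].

As for the first question, Usher [U2] determined the sums of Kodaira dimension $-\infty$ and $0$. We know of no earlier result showing that a minimal manifold of general type is not a sum. We begin with this question.

Write $X=X_1\#_\Sigma X_2$ for the sum of two closed symplectic 4-manifolds along a connected surface $\Sigma$. Unless stated otherwise, $\Sigma$ has positive genus. The two sides of $X$ meet in a circle bundle $Y\to\Sigma$, which we call the **neck**. The sum is **trivial** if one of the $X_i$ is an $S^2$-bundle with $\Sigma$ as a section. Cutting off a tubular neighborhood of any symplectic surface displays $X$ as a trivial sum, so only the nontrivial sums are of interest.

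**Theorem 1.1 (Loop theorem).** *Let $(X,\omega)$ be a closed symplectic 4-manifold of one of the following kinds:*

*(a) $X$ is a Kähler surface of nonpositive sectional curvature, and $\omega$ is joined to the Kähler form by a path of symplectic forms;*

*(b) $X$ is a surface bundle whose base and fibre have genus at least 2, and the fibres are $\omega$-symplectic.*

*If $(X,\omega)$ is a nontrivial symplectic sum with neck $Y$, then $\pi_1(Y)\to\pi_1(X)$ is injective.*

Some hypothesis on $X$ is needed, since the K3 surface is the sum of two rational elliptic surfaces.

**Proof (Sketch).** Let $\hat X\to X$ be a covering, and let $\hat Y$ be a component of the preimage of $Y$ to which the circle fibres lift. Then $\hat Y$ is a circle bundle over a covering $\hat\Sigma$ of $\Sigma$. Over each simple closed curve $c\subset\hat\Sigma$ lies a Lagrangian torus. We call it a **rim torus** if $c$ is not contractible in $\hat\Sigma$. A compact set is **displaceable** if some compactly supported Hamiltonian isotopy moves it off itself. The theorem follows by comparing two facts.

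**Proposition 1.2.** *Let $X$ be a nontrivial symplectic sum such that $\omega$ vanishes on $\pi_2(X)$. Then no rim torus in any covering of $X$ is displaceable.*

**Proposition 1.3.** *Let $(X,\omega)$ be as in Theorem 1.1, and let $X_H$ be the covering corresponding to a trivial or infinite cyclic subgroup $H\subset\pi_1(X)$. Then every compact subset of $X_H$ is displaceable.*

These are proved in §2 and §4. In §3 we show that a kernel of $\pi_1(Y)\to\pi_1(X)$ would produce a rim torus in some $X_H$. $\Box$

Recall that a surface bundle is *atoroidal* if its fundamental group contains no $\mathbf Z^2$. Closed examples were constructed by Kent and Leininger [KL].

**Corollary 1.4.** *Let $(X,\omega)$ be as in Theorem 1.1, and suppose that $X$ is a Kähler surface of negative sectional curvature, an irreducible quotient of the bidisc, or an atoroidal surface bundle. Then $(X,\omega)$ is not a nontrivial symplectic sum. If a blow-up of $(X,\omega)$ is a sum $X_1\#_\Sigma X_2$, then this sum becomes trivial after blowing down exceptional spheres in the $X_i-\Sigma$.*

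**Proof.** The group $\pi_1(Y)$ contains $\mathbf Z^2$. This settles the first case, by Preissmann's theorem, and the third.

In the second case a finite index subgroup $\Gamma\subset\pi_1(X)$ is an irreducible torsion-free lattice in $PSL_2(\mathbf R)^2$. It projects injectively to each factor, so the centralizers of its nontrivial elements are abelian. If $\pi_1(Y)$ injected, then $\pi_1(Y)\cap\Gamma$ would be abelian, since it has nontrivial centre, and hence isomorphic to $\mathbf Z^3$. By the flat torus theorem this is impossible, because the bidisc has rank two.

Given a decomposition of a blow-up, blow down exceptional spheres in the $X_i-\Sigma$ until none remain. By Usher [U1, Theorem 1.1] the resulting sum is either trivial or minimal. If it is minimal, it is symplectomorphic to $(X,\omega)$, because a manifold that is neither rational nor ruled has a unique minimal model [M2]. It is then trivial by the first part. $\Box$

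Thus no form in the Kähler deformation class of a compact ball quotient arises from a nontrivial sum. The corollary also covers manifolds that are not Kähler. Indeed, infinitely many atoroidal bundles have signature zero [LMR]. A complex structure on such a bundle would make it a holomorphic family of curves [Ko], and signature zero would then force finite monodromy, and hence a subgroup $\mathbf Z^2$.

We now turn to the second question. Given $A\in SL_2(\mathbf Z)$, sum $T^2\times S^2$ to itself along the tori $T^2\times\{0\}$ and $T^2\times\{\infty\}$, using the map $A$ and the product framings. The result is
$$X_A=M_A\times S^1,\qquad \omega_A=dx\wedge dy+dt\wedge d\theta,$$
where $M_A$ is the quotient of $T^2\times\mathbf R$ by $(w,t)\mapsto(Aw,t-1)$. These forms were studied by Geiges [Ge].

Let $P$ be the matrix which interchanges $x$ and $y$. The map $(w,t,\theta)\mapsto(Pw,t,-\theta)$ is an orientation preserving diffeomorphism $X_A\to X_{PAP}$. It pulls $\omega_{PAP}$ back to $-\omega_A$.

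**Theorem 1.5 (Equal Chern classes).** *For $k\ge2$ let*
$$A=\begin{pmatrix}2k^2+2k+1&2k+1\\2k+1&2\end{pmatrix}.$$
*Then $\omega_A$ and $-\omega_A$ are homotopic through nondegenerate 2-forms, and in particular have the same first Chern class. They are not weakly deformation equivalent. Thus the sums $(X_A,\omega_A)$ and $(X_{PAP},\omega_{PAP})$ are diffeomorphic but inequivalent. They remain inequivalent after taking the product with any closed simply connected symplectic manifold.*

Donaldson asked whether diffeomorphic symplectic 4-manifolds must become equivalent after multiplication by $S^2$. Hirschi and Wang [HW] found counterexamples that are detected by the first Chern class. Theorem 1.5 gives counterexamples, not simply connected, in which the almost complex structures are homotopic.

**Remark 1.6.** (i) Theorem 1.5 is elementary, and it falls short of settling the uniqueness problem. Its two forms differ by a sign, and no diffeomorphism makes them cohomologous. We do not know whether two cohomologous forms on a closed 4-manifold can be inequivalent. Nor do we know whether two forms with equal Chern classes can be inequivalent when a change of sign is also allowed.

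(ii) Sums along spheres add nothing to Corollary 1.4. By Gompf [Go], the only one that can produce a minimal non-ruled manifold, other than by returning a summand or blowing down $(-1)$-spheres, is the rational blow-down of a $(-4)$-sphere. The result contains an $\mathbf RP^2$ with nonzero mod 2 self-intersection. In an aspherical manifold this would lift to the contractible universal cover, which is impossible.

## 2. The neck of a sum

Usher [U1] proved that nontrivial sums are minimal, unless an exceptional sphere is already present in some $X_i-\Sigma$, by breaking holomorphic spheres along the neck. We apply his method to discs with boundary on a rim torus.

### 2.1 Necks and rim tori

Let $\pi:Y\to\Sigma$ be the neck, $\alpha$ a connection form on it, and $R$ the generator of the circle action. The neck has a collar
$$N=Y\times(-2\delta,2\delta),\qquad \omega=\pi^*\sigma+d(r\alpha),$$
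where $\sigma$ is an area form on $\Sigma$ and $r$ is the second coordinate. The preimage in $Y\times\{0\}$ of a curve in $\Sigma$ is Lagrangian, and the same holds in any covering.

Cut $X$ along the two hypersurfaces $r=\pm\delta$ in the sense of Lerman [Le]. The two outer pieces are deformations of the pairs $(X_i,\Sigma)$. Such a deformation does not affect triviality, so from now on $X_1,X_2$ denote these pieces. We need the following result, which is the final proposition of [U1, §3].

**Usher's theorem.** *Let $\Sigma$ be a symplectic surface of positive genus in a closed symplectic 4-manifold $Z$. Suppose that $Z-\Sigma$ contains no symplectic $(-1)$-sphere, and that $Z$ is not an $S^2$-bundle with $\Sigma$ as a section. If $J$ is tame and preserves $T\Sigma$, then every $J$-holomorphic sphere $C$ in $Z$ satisfies*
$$c_1(Z)\cdot C-\Sigma\cdot C\le0. \tag{1}$$

Usher states this for simple spheres, and it follows at once for their multiple covers.

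Fix a complex structure on $\Sigma$. We use compatible almost complex structures on $X$ which, on $N$, lift this structure to $\ker\alpha\cap\ker dr$ and send $\partial_r$ to $f(r)R$ for some positive function $f$. For any such structure, $TX|_N$ is the sum of $\pi^*T\Sigma$ and the trivial line bundle spanned by $R$. Hence $v\mapsto R\wedge v$ is an isomorphism
$$\pi^*T\Sigma\;\cong\;\det\nolimits_{\mathbf C}TX|_N. \tag{2}$$
It has two properties that we will use.

* Along the torus $T$ lying over a curve $c$, it takes the real line $Tc$ to the real line $\det_{\mathbf R}TT$.
* In $X_i$ the field $R$ rotates the normal bundle of $\Sigma$ and vanishes to first order on $\Sigma$. So (2) extends across $\Sigma$ as an isomorphism from $\pi^*T\Sigma$ to $\det_{\mathbf C}TX_i\otimes\mathcal O(-\Sigma)$.

### 2.2 Discs with boundary on a rim torus

We denote the Maslov index of a disc by $\mu$.

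**Lemma 2.1.** *Let $(X,\omega)$ be a closed symplectic 4-manifold such that $\omega$ vanishes on $\pi_2(X)$, and let $T$ be a displaceable Lagrangian torus in a covering $\hat X$. There is a constant $E$ with the following property. For every compatible $J$ on $X$, the torus $T$ bounds a $J$-holomorphic disc in $\hat X$ with area at most $E$ and $\mu>0$.*

**Proof.** Choose $E$ larger than the displacement energy of $T$. The pull-back of $J$ is geometrically bounded, as is any compactly supported perturbation $J'$ of it. Chekanov's theorem [Ch] says that the displacement energy is at least the smallest area of a nonconstant $J'$-holomorphic sphere or disc with boundary on $T$. There are no such spheres, so there is a nonconstant $J'$-disc of area at most $E$.

By Lazzarini [La], the class of a nonconstant disc is a positive integral combination of classes of simple discs. Hence there is a simple $J'$-disc of area at most $E$.

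By monotonicity, when $J'$ is close to $J$ all discs of area at most $E$ lie in a fixed compact set. Take $J'$ generic on a neighborhood of this set. The unparametrized simple discs in question then form manifolds of dimension $\mu-1$, so our disc has $\mu\ge1$.

Now let $J'\to J$. By Gromov compactness these discs converge to a union of $J$-holomorphic discs with total area at most $E$ and positive total Maslov index. One of them has $\mu>0$. $\Box$

**Proof of Proposition 1.2.** Suppose that the rim torus $T\subset\hat X$ over $c\subset\hat\Sigma$ is displaceable. Choose structures $J_n$ as in §2.1 which stretch the neck along $r=\pm\delta$ and are independent of $n$ away from these two hypersurfaces. As usual, we arrange that the limiting structure on $X_i-\Sigma$ extends to a tame structure on $X_i$ preserving $T\Sigma$. Lemma 2.1 gives $J_n$-holomorphic discs
$$u_n:(D,\partial D)\to(\hat X,T),\qquad \int u_n^*\omega\le E,\qquad \mu(u_n)>0.$$

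Project the $u_n$ to the closed manifold $X$, and apply the compactness theorem for neck stretching [BEHWZ, CM]. The boundary condition lies in $r=0$, where $J_n$ does not change. The image of $T$ in $X$ may be only immersed. Its double points play no role, since the local analysis near $\partial D$ can be done in $\hat X$, where $T$ is embedded.

A subsequence converges to a holomorphic building of genus zero, whose punctures are asymptotic to multiples of circle fibres. By removal of singularities, its components in $X_i-\Sigma$ extend to holomorphic spheres $C_{ij}$ in $X_i$.

We need only the following topological consequence. For large $n$, after a small homotopy of $u_n$ fixed near $\partial D$, there are disjoint circles in the interior of $D$, each of which maps into a circle fibre of $N$. They divide $D$ into planar pieces. Each piece either maps into $N$, or maps into some $X_i-\Sigma$. A piece of the second kind, capped off by normal discs of $\Sigma$, represents a sum of some of the classes $[C_{ij}]$, and each $C_{ij}$ occurs once.

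Along each dividing circle, trivialize $\det_{\mathbf C}TX$ by using (2) and a constant vector in $T\Sigma$. Then $\mu(u_n)$ is the sum of contributions from three kinds of pieces.

1. *A piece in $N$ which does not contain $\partial D$.* Project it to $\Sigma$ and collapse its boundary circles. This gives a map $S^2\to\Sigma$, and the contribution is twice the Chern number of $T\Sigma$ on it. This vanishes because $\pi_2(\Sigma)=0$.

2. *The piece containing $\partial D$.* In $\hat X$ it lies in the collar of $\hat Y$. Project it to $\hat\Sigma$ and collapse its inner boundary circles. This gives a map $(D,\partial D)\to(\hat\Sigma,c)$. By the first property of (2), the contribution is the Maslov index of this map with respect to $(T\hat\Sigma,Tc)$. Now $\hat\Sigma$ is aspherical and $c$ has infinite order in $\pi_1(\hat\Sigma)$, so $\pi_2(\hat\Sigma,c)=0$. The contribution again vanishes.

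3. *A piece in $X_i-\Sigma$.* By the second property of (2), it contributes $2(c_1(X_i)-\Sigma)\cdot C$, where $C$ is its capped-off class.

Therefore
$$\mu(u_n)=2\sum_{i,j}\bigl(c_1(X_i)\cdot C_{ij}-\Sigma\cdot C_{ij}\bigr).$$
Since $\omega$ vanishes on $\pi_2(X)$, there are no symplectic spheres in $X_i-\Sigma$. Since the sum is also nontrivial, Usher's theorem applies to both pairs $(X_i,\Sigma)$. By (1) we get $\mu(u_n)\le0$, a contradiction. $\Box$

## 3. Proofs of the main results

**Proof of Theorem 1.1.** In both cases $X$ is aspherical. Thus $\omega$ vanishes on $\pi_2(X)$, and $\pi_1(X)$ is torsion-free. Let $\iota:\pi_1(Y)\to\pi_1(X)$ be induced by the inclusion, and let $m\in\pi_1(Y)$ be the class of the fibre. We claim:

$(*)$ *If $H\subset\pi_1(X)$ is trivial or infinite cyclic and contains $\iota(m)$, then $\iota^{-1}(H)=\langle m\rangle$.*

Indeed, one component $\hat Y$ of the preimage of $Y$ in $X_H$ has fundamental group $\iota^{-1}(H)$. It is a circle bundle over a surface $\hat\Sigma$ with $\pi_1(\hat\Sigma)=\iota^{-1}(H)/\langle m\rangle$. If this group is nontrivial, then $\hat\Sigma$ contains a noncontractible simple closed curve. The rim torus over this curve is displaceable by Proposition 1.3, contradicting Proposition 1.2. This proves $(*)$.

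Suppose that $\iota(m)=1$. Since $\Sigma$ has positive genus, there is an element $\gamma\in\pi_1(Y)$ outside $\langle m\rangle$. Then $H=\langle\iota(\gamma)\rangle$ violates $(*)$.

So $\iota(m)\ne1$, and $\iota$ is injective on $\langle m\rangle$ because $\pi_1(X)$ is torsion-free. On the other hand, $(*)$ with $H=\langle\iota(m)\rangle$ shows that $\ker\iota\subset\langle m\rangle$. Hence $\iota$ is injective. $\Box$

When $b^+=1$ the classes of positive square form two opposite cones, and a deformation class of symplectic forms stays in one of them (compare Li–Liu [LL]). For Theorem 1.5 we show that no diffeomorphism interchanges the two cones. This rests on the following lemma.

**Lemma 3.1.** *Let $A$ be as in Theorem 1.5. If $C\in GL_2(\mathbf Z)$ satisfies $CAC^{-1}=A^{\pm1}$, then $\det C=1$.*

**Proof.** Put
$$U=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad L=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
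It is classical that two positive words in $U$ and $L$, each containing both letters, are conjugate in $SL_2(\mathbf Z)$ only if they are cyclic permutations of each other; see [Gu, Proposition 2.1]. Direct multiplication gives
$$A=U^kLUL^k,\qquad PAP=L^kULU^k.$$
Read cyclically, the block $U^k$ is followed by a single $L$ in the first word and by $L^k$ in the second. As $k\ge2$, the two matrices are not conjugate in $SL_2(\mathbf Z)$.

The inverse of any matrix in $SL_2(\mathbf Z)$ is conjugate in that group to its transpose. Since $A$ is symmetric, $A^{-1}$ is conjugate to $A$. If $\det C=-1$, then $CP\in SL_2(\mathbf Z)$ conjugates $PAP$ to $A^{\pm1}$, which we have just excluded. $\Box$

**Proof of Theorem 1.5.** Write $X=X_A$ and $\omega=\omega_A$. Let $\lambda^{\pm1}>0$ be the eigenvalues of $A$. Choose linear coordinates $u,v$ on $\mathbf R^2$ such that
$$u\circ A=\lambda u,\qquad v\circ A=\lambda^{-1}v,\qquad du\wedge dv=dx\wedge dy.$$
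The forms $e^1=\lambda^tdu$, $e^2=\lambda^{-t}dv$, $e^3=dt$ and $e^4=d\theta$ descend to a coframe on $X$. For $0\le s\le\pi$ the form
$$\cos s\,(e^1\wedge e^2+e^3\wedge e^4)+\sin s\,(e^1\wedge e^3-e^2\wedge e^4)$$
has square $2\,e^1\wedge e^2\wedge e^3\wedge e^4$. These forms give the required homotopy from $\omega$ to $-\omega$.

Since $1$ is not an eigenvalue of $A$, the space $H^2(X;\mathbf R)$ has basis $a=[dx\wedge dy]$, $b=[dt\wedge d\theta]$, and $a^2=b^2=0$. So a symplectic class $pa+qb$ has $pq\ne0$. The coefficient $p$ is the area of the torus fibre $F$. Its sign is therefore constant along any path of symplectic forms.

The subgroup $\Lambda=\pi_1(F)\cong\mathbf Z^2$ is the kernel of $\pi_1(X)\to H_1(X;\mathbf Q)$. Every automorphism of $\pi_1(X)$ therefore restricts to some $C\in GL(\Lambda)$. The conjugation action of $\pi_1(X)$ on $\Lambda$ has image $\langle A\rangle$, so $CAC^{-1}=A^{\pm1}$. By Lemma 3.1, $\det C=1$.

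Since $X$ is aspherical and $[F]$ is the image of the generator of $H_2(\Lambda)$, every automorphism of $\pi_1(X)$ fixes $[F]\in H_2(X)$. Thus $\phi^*(-\omega)$ gives $F$ negative area for every diffeomorphism $\phi$, and it cannot be deformed to $\omega$.

Finally, let $(Z,\omega_Z)$ be closed and simply connected, of dimension $2n$. Write a class in $H^2(X\times Z;\mathbf R)$ as $pa+qb+z$ with $z\in H^2(Z;\mathbf R)$. Its top power is a nonzero constant times the polynomial
$$V=pq\int_Zz^n.$$
So the sign of $p$ is again constant under deformation.

Let $\phi$ be a diffeomorphism of $X\times Z$. It preserves $V$ up to sign, so $p\circ\phi^*$ is a linear factor of $V$. Hence $p\circ\phi^*$ is a multiple of $p$, a multiple of $q$, or a function of $z$ alone. The span of $a$ and $b$ is the image of $H^2(\pi_1(X\times Z);\mathbf R)$, and $\phi$ acts on it through an automorphism of $\pi_1(X)$. Thus $p\circ\phi^*=p$ on this span. It follows that $p\circ\phi^*=p$ everywhere, so $\omega+\omega_Z$ and $-\omega+\omega_Z$ are inequivalent. $\Box$

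## 4. Shrinking and displacing

It remains to prove Proposition 1.3. In the Kähler case we shrink a compact set towards a point or a closed geodesic. This adapts McDuff's proof [M1] that the universal cover is symplectically standard. For surface bundles we instead enlarge the base.

**Lemma 4.1.** *Proposition 1.3 holds in case (a) of Theorem 1.1.*

**Proof.** Let $\omega_0$ be the Kähler form and $J$ the complex structure. All norms refer to the Kähler metric. Let $C\subset X_H$ be a point if $H$ is trivial, and otherwise the closed geodesic covered by an axis of $H$. Because the curvature is nonpositive, the normal exponential map of $C$ is a diffeomorphism. The distance $\rho$ from $C$ is proper, and $f=\rho^2/2$ is smooth and convex. Any time-dependent vector field with norm $O(\rho)$ is complete.

Let $h_t$, $0\le t\le1$, be multiplication by $t$ in normal exponential coordinates. Convexity of the distance function shows that $h_t$ is 1-Lipschitz, and its velocity has norm $\rho$. Also $h_0^*$ annihilates 2-forms, since $\dim C\le1$. The homotopy formula therefore gives every bounded closed 2-form a primitive of norm $O(\rho)$, which depends linearly on the form.

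Apply this to the derivative of a path of symplectic forms on $X$ from $\omega_0$ to $\omega$. These forms are uniformly nondegenerate, so Moser's vector field has norm $O(\rho)$ and is complete. Hence $(X_H,\omega)$ is symplectomorphic to $(X_H,\omega_0)$.

Next put $\beta=-df\circ J$ and $\omega_1=d\beta$. This is a $(1,1)$-form, and
$$\omega_1(v,Jv)=\mathrm{Hess}f(v,v)+\mathrm{Hess}f(Jv,Jv).$$
Suppose that $v$ is tangent to a fibre of $h_0:X_H\to C$. Along the normal geodesic, parametrized by $[0,1]$, we have $v=W(1)$ for a Jacobi field $W$ with $W(0)=0$ and $W'(0)$ normal to $C$. Since $|W|$ is convex,
$$\mathrm{Hess}f(v,v)=\langle W'(1),W(1)\rangle\ge|v|^2.$$
The fibres of $h_0$ have dimension at least three, so every complex line contains such a vector $v\ne0$. As $\mathrm{Hess}f\ge0$, we conclude that $\omega_1(v,Jv)\ge|v|^2$ for all $v$.

The same inequality holds for each form $(1-t)\omega_0+t\omega_1$. Moreover $\omega_1-\omega_0$ has a primitive of norm $O(\rho)$, because $|\beta|=\rho$. Moser's vector field is again complete, so $(X_H,\omega_0)$ is symplectomorphic to $(X_H,\omega_1)$.

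The Liouville field $\xi$ of $\beta$ is the gradient of $f$ in the metric $\omega_1(\cdot,J\cdot)$. It satisfies $|\xi|^2\le df(\xi)\le\rho|\xi|$, so it is complete. Since $f$ is proper and has no critical points outside $C$, the backward flow of $\xi$ carries any compact set into any given neighborhood of $C$.

A point or a circle in a symplectic 4-manifold is displaceable by general position, and hence so is a small closed neighborhood of it. Conjugating the displacing isotopy by the Liouville flow gives a compactly supported Hamiltonian isotopy which displaces the original set. $\Box$

**Lemma 4.2.** *Proposition 1.3 holds in case (b) of Theorem 1.1.*

**Proof.** Let $\Pi:X\to B$ be the bundle. The $\omega$-orthogonal complements of the fibres form a connection. Let $\sigma$ be a hyperbolic area form on $B$, with sign chosen so that $\omega=\kappa\,\Pi^*\sigma$ on horizontal planes for a positive function $\kappa$. The forms $\omega_s=\omega+s\,\Pi^*\sigma$, $s\ge0$, are symplectic and define the same connection.

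The covering $X_H$ fibres over the covering $B_H$ of $B$ that corresponds to $\Pi_*H$. Either $B_H$ is a plane, or $B_H$ is an annulus and the fibres are planes. Let $C\subset B_H$ be a point in the first case and the core geodesic in the second.

Let $\rho$ be the distance from $C$. In the two cases respectively, put
$$\xi=\tanh(\rho/2)\,\partial_\rho,\qquad \xi=\tanh(\rho)\,\partial_\rho .$$
This is a smooth bounded vector field which points away from $C$ and satisfies $d(\iota_\xi\sigma)=\sigma$. Let $\tilde\xi$ be its horizontal lift.

The time-dependent field $-\tilde\xi/(\kappa+s)$ is bounded in a metric lifted from $X$, so it is complete. Its flow $\psi_s$ satisfies $\psi_s^*\omega_s=\omega$. This flow moves each point horizontally, over the radial segment which joins its projection to $C$. Hence, given a compact set $K$, all the sets $\psi_s(K)$ lie in one compact set $K_1$. It suffices to displace $K_1$ in $(X_H,\omega_s)$ for some $s$.

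Suppose first that $B_H$ is a plane. It has infinite area, so there is a compactly supported function $G$ on it whose time-one flow displaces $\Pi(K_1)$. The $\omega_s$-Hamiltonian field of $s\,G\circ\Pi$ is $s/(\kappa+s)$ times the horizontal lift of the Hamiltonian field of $G$. As $s\to\infty$ it converges to that lift, so its time-one flow displaces $K_1$ for large $s$. We may cut off the Hamiltonian outside a compact neighborhood of the trajectories of $K_1$.

Now suppose that $B_H$ is an annulus. Trivialize $X_H$ smoothly as $B_H\times\mathbf R^2$. Choose a compact annulus $B_1$ and a closed disc $D$ such that $K_1$ lies in the interior of $B_1\times D$. The fibres have infinite area. So there is a closed disc $D'\supset D$ whose least area in the fibres over $B_1$ is more than ten times the greatest area of $D$ in those fibres.

By Moser's theorem with parameters, the pairs $(D',D)$ over $B_1$ can be identified, smoothly in the base point and preserving area, with pairs of concentric round discs. In these coordinates a single function, supported in the interior of every outer disc, has a time-one flow which displaces every inner disc. Cutting it off near $\partial B_1$ gives a compactly supported function $G$ on $X_H$ whose fibrewise Hamiltonian flow displaces $K_1$.

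The $\omega_s$-Hamiltonian field of $G$ is the sum of this fibrewise field and a horizontal field of size $O(1/s)$. Thus it too displaces $K_1$ when $s$ is large. $\Box$

Lemmas 4.1 and 4.2 prove Proposition 1.3, and so complete the proof of Theorem 1.1.
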